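\documentclass[letterpaper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Multiplicative Duffin--Schaeffer with a moving target]{The multiplicative Duffin--Schaeffer theorem with a fixed or moving target}
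\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fr\"uhwirth and Hauke (2024) determined the functions $\psi$ for which almost every $\alpha\in\RR^k$ admits infinitely many $q$ with
\[
\prod_{i=1}^k|q\alpha_i-a_i|<\psi(q)\qquad\text{for some } a_1,\dots,a_k \text{ coprime to } q,
\]
and they asked whether their criterion survives an inhomogeneous shift. For $k=1$ it is now known to fail. We show that it holds for every $k\geq2$, every shift and every $\psi$, even if the shift changes arbitrarily with $q$. The same argument gives Gallagher's multiplicative theorem with a moving target and without monotonicity. In both settings we also obtain an asymptotic formula, in mean, for the number of solutions.
\end{abstract}

\maketitle

\section{Introduction}

Given $\psi:\NN\to\RR_{\geq0}$ and $\gamma\in\RR^k$, let
\[
D_k^\times(\psi,\gamma)=\Big\{\alpha\in[0,1]^k:\prod_{i=1}^k\ \min_{\gcd(a,q)=1}|q\alpha_i-a-\gamma_i|<\psi(q)\text{ for infinitely many }q\in\NN\Big\},
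\]
and let $W_k^\times(\psi,\gamma)$ be the set obtained by taking the minima over all $a\in\ZZ$. These sets are the subject of the metric theory surrounding Littlewood's conjecture.

Gallagher~\cite{Gallagher} found the Lebesgue measure of $W_k^\times(\psi,0)$ for decreasing $\psi$. Beresnevich, Haynes and Velani~\cite{BHV} proposed versions of his theorem for arbitrary $\psi$, one for each of the two sets. Their coprime problem was settled, with a corrected series, by the following theorem. Its case $k=1$ is the Duffin--Schaeffer conjecture, proved by Koukoulopoulos and Maynard~\cite{KM}.

\begin{theorem*}[Fr\"uhwirth--Hauke, \cite{FH}]
Let $k\geq1$ and $\psi:\NN\to[0,1/2]$. Then $D_k^\times(\psi,0)$ has measure $0$ or $1$ according as
\begin{equation}\label{eq:FH}
\sum_{q=1}^\infty\Big(\frac{\varphi(q)}q\Big)^k\psi(q)\Big(\log\frac{q}{\varphi(q)\psi(q)}\Big)^{k-1}
\end{equation}
converges or diverges.
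\end{theorem*}

\begin{remark*}[On notation]
We write $\lambda$ for Lebesgue measure, $\varphi$ for Euler's function and $\tau$ for the divisor function. By $\log x$ we mean $\max\{1,\ln x\}$, while $\log_2$ is the ordinary logarithm to base $2$. Terms with $\psi(q)=0$ are omitted from all series. Implied constants may always depend on $k$.
\end{remark*}

The following problem is raised in \cite[Section~1.5]{FH}, and again by Tan and Zhou in the remarks after \cite[Theorem~1.3]{TZ}.

\begin{question}[Inhomogeneous multiplicative Duffin--Schaeffer problem]\label{q:main}
Let $k\geq2$. Does the divergence of \eqref{eq:FH} imply that $\lambda(D_k^\times(\psi,\gamma))=1$ for every $\gamma\in\RR^k$?
\end{question}

The proof in \cite{FH} applies the one-dimensional theory along fibers. That route is closed for Question~\ref{q:main}, because the one-dimensional inhomogeneous statement is false~\cite{HTetal,HL}.

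Two partial answers are known. For $k\geq3$, a theorem of Hauke and Ram\'irez~\cite{HR} on simultaneous approximation gives full measure if \eqref{eq:FH} still diverges after its logarithm is deleted. For $k\geq2$, Tan and Zhou \cite[Theorem~1.3]{TZ} obtain full measure if \eqref{eq:FH} diverges over a set of denominators on which either $\varphi(q)/q$ is bounded away from $0$, or distinct elements satisfy $\gcd(q,r)\ll\max\{q,r\}^{c}$ with $c<1-1/k$.

Here we answer Question~\ref{q:main} affirmatively (Theorem~\ref{thm:coprime}). We also treat unrestricted numerators (Theorem~\ref{thm:free}) and count solutions (Theorem~\ref{thm:count}).

\subsection{Coprime numerators}

Our results allow the target to move. From now on $\gamma=(\gamma_q)_{q\geq1}$ is any sequence in $\RR^k$, and the definitions of $D_k^\times$ and $W_k^\times$ are read with $\gamma_{q,i}$ in place of $\gamma_i$.

\begin{theorem}\label{thm:coprime}
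Let $k\geq2$, let $\gamma$ be a sequence in $\RR^k$, and let $\psi:\NN\to\RR_{\geq0}$. Put $V(q)=(\varphi(q)/q)^k\psi(q)$. Then
\[
\lambda(D_k^\times(\psi,\gamma))=
\begin{cases}
0&\text{if }\sum V(q)\big(\log\frac1{V(q)}\big)^{k-1}<\infty,\\[1ex]
1&\text{if }\sum V(q)\big(\log\frac1{V(q)}\big)^{k-1}=\infty.
\end{cases}
\]
\end{theorem}

When $\psi\leq1/2$, the logarithms here and in \eqref{eq:FH} agree up to a factor of at most $k$. So the case of a constant sequence $\gamma$ answers Question~\ref{q:main}. The proof does not use \cite{KM}, and it therefore also gives a new proof of the Fr\"uhwirth--Hauke theorem for $k\geq2$.

\subsection{Unrestricted numerators and the number of solutions}

Chow and Technau~\cite{CT} extended Gallagher's theorem to a fixed shift. For $k\geq2$, monotonicity was removed by Hauke-Treuer and Ram\'irez~\cite{HTR} in the homogeneous case, and by Tan and Zhou \cite[Theorem~1.1]{TZ} for a fixed shift. We show that the shift need not be fixed.

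\begin{theorem}\label{thm:free}
Theorem~\ref{thm:coprime} remains true with $W_k^\times(\psi,\gamma)$ in place of $D_k^\times(\psi,\gamma)$ and with $V(q)=\psi(q)$.
\end{theorem}

Fr\"uhwirth and Hauke also ask for an asymptotic count of solutions, already when $\gamma=0$. In either of our two settings, let $N(Q,\alpha)$ be the number of $q\leq Q$ for which the defining inequality holds, and put
\[
\Psi(Q)=c_k\sum_{q\leq Q}V(q)\Big(\log\frac1{V(q)}\Big)^{k-1},\qquad c_k=\frac{2^k}{(k-1)!}.
\]

\begin{theorem}\label{thm:count}
In the setting of Theorem~\ref{thm:coprime} or Theorem~\ref{thm:free}, suppose that $V(q)\to0$ and $\Psi(Q)\to\infty$. Then
\[
\int_{[0,1]^k}|N(Q,\alpha)-\Psi(Q)|\,d\alpha=o(\Psi(Q)).
\]
\end{theorem}

\begin{remark*}
In particular $N(Q,\alpha)/\Psi(Q)\to1$ in measure. We do not prove convergence almost everywhere.
\end{remark*}

\subsection{Remarks on the proof}

We estimate a second moment. As in \cite{HTR} and \cite{TZ}, we cut off the long arms of the hyperbolic regions and then apply the Dyer--Harman bound for GCD sums~\cite{DH}. The overlap estimate comes from a count of numerator pairs in the manner of \cite{PV,HR}. We measure all lengths in units of the mean gap between the permitted numerators, and then the estimate loses no factor $q/\varphi(q)$. This is enough for $k\geq3$.

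For $k=2$ one term remains, and it is just too large. It comes from pairs of denominators whose grids line up in both coordinates. For a fixed shift and unrestricted numerators, one can discard the offending numerators with the help of a rational approximation to the shift \cite{Schmidt,AHR,TZ}. For a moving target no such approximation is available. We instead regard the alignments as edges of a graph and show that each $4$-cycle satisfies an exact identity (Lemma~\ref{lem:cycle}). After a small proportion of numerators is discarded, the counting argument of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST} shows that the graph is sparse.

The two settings are handled together. Fix a set $\cP$ of primes, and call $a\in\ZZ$ \emph{$q$-admissible} if no prime of $\cP$ divides $\gcd(a,q)$. A vector is $q$-admissible if each of its coordinates is. The $q$-admissible integers have density
\[
\delta(q)=\prod_{p\in\cP,\ p\mid q}\Big(1-\frac1p\Big).
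\]
Put $V(q)=\delta(q)^k\psi(q)$, and let $A_q$ be the set of $\alpha\in[0,1]^k$ such that
\begin{equation}\label{eq:Aq}
\delta(q)(q\alpha-a-\gamma_q)\in H_q:=\{x\in\RR^k:|x_1\cdots x_k|<V(q)\}
\end{equation}
for some $q$-admissible $a\in\ZZ^k$. Then $\limsup A_q$ is $D_k^\times(\psi,\gamma)$ when $\cP$ contains every prime, and it is $W_k^\times(\psi,\gamma)$ when $\cP$ is empty.

Whenever a pair of denominators $q,r$ is under discussion, we write
\[
g=\gcd(q,r),\qquad q=gd,\qquad r=ge .
\]

\section{Measure theoretic lemmas}

The first lemma gives the convergence halves of our theorems. Its first assertion is known; see \cite[Lemma~2.1]{TZ}.

\begin{lemma}\label{lem:size}
With $V=V(q)$, we have $\lambda(A_q)\ll V(\log\frac1V)^{k-1}$. Moreover,
\[
\lambda(A_q)\leq(c_k+o(1))\,V\Big(\log\frac1V\Big)^{k-1}\qquad\text{as }V\to0 .
\]
\end{lemma}

\begin{proof}
Let $\xi_i=2\delta(q)\min_a|q\alpha_i-a-\gamma_{q,i}|$, where $a$ runs over the $q$-admissible integers. These are independent random variables on $[0,1]^k$ with $\lambda(\xi_i<t)\leq t$, and $A_q=\{\xi_1\cdots\xi_k<2^kV\}$. Replacing them one at a time by independent uniform variables on $[0,1]$ cannot decrease the probability of this event. A product of $k$ such uniform variables is less than $t\in(0,1]$ with probability $t\sum_{h=0}^{k-1}(\ln\frac1t)^h/h!$. Both assertions follow.
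\end{proof}

We will pass from second moments to our conclusions by the next lemma.

\begin{lemma}\label{lem:mean}
Let $0<\eps\leq1$, and let $0\leq F^*\leq F$ be functions on a probability space with
\[
\int F=M,\qquad\int F^*\geq(1-\eps)M,\qquad\int(F^*)^2\leq(1+\eps)M^2 .
\]
Then $\int|F-M|\leq3\sqrt\eps\,M$.
\end{lemma}

\begin{proof}
We have $\int(F-F^*)\leq\eps M$ and $\int(F^*-M)^2\leq3\eps M^2$. Apply the triangle and Cauchy--Schwarz inequalities.
\end{proof}

\section{Number theoretic lemmas}

We use without comment the standard estimates
\[
\frac n{\varphi(n)}\leq\tau(n)\ll_\eps n^\eps,\qquad\sum_{n\leq x}\frac n{\varphi(n)}\ll x,\qquad\prod_{p\leq x}\Big(1-\frac1p\Big)^{-1}\ll\log x .
\]
The only other result we import is the following.

\begin{proposition}[Dyer--Harman, {\cite[Theorem~1]{DH}}]\label{prop:DH}
For every $\eps>0$ and every finite set $\cQ\subset\NN$,
\[
\sum_{q,r\in\cQ}\frac{\gcd(q,r)}{\sqrt{qr}}\ll_\eps(\#\cQ)^{1+\eps}.
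\]
\end{proposition}

The summand equals $(de)^{-1/2}$. We need a version with weights and with a little room in the exponent; compare \cite[Lemma~4.2]{TZ}.

\begin{lemma}\label{lem:gcd}
Let $0<c\leq1/2$ and $M\geq1$. Let $\cQ\subset\NN$ be finite, and let $j_q\in\NN$ satisfy $\sum_{q\in\cQ}2^{-j_q}\leq M$. Then
\[
\sum_{q,r\in\cQ}2^{-(1/2+c)(j_q+j_r)}(de)^{-1/2+c/4}\ll_c M^{3/2}.
\]
\end{lemma}

\begin{proof}
The set $\cQ_j=\{q\in\cQ:j_q=j\}$ has $n_j\leq2^jM$ elements. The kernel $(de)^{-1/2}$ is positive semidefinite, because $\gcd(q,r)=\sum_{n\mid q,\,n\mid r}\varphi(n)$. So the Cauchy--Schwarz inequality and Proposition~\ref{prop:DH} give
\[
\sum_{q\in\cQ_j,\ r\in\cQ_{j'}}(de)^{-1/2}\ll_c(n_jn_{j'})^{1/2+c/4}.
\]
By H\"older's inequality,
\[
\sum_{q\in\cQ_j,\ r\in\cQ_{j'}}(de)^{-1/2+c/4}\ll_c(n_jn_{j'})^{(1/2+c/4)(1-c/2)+c/2}\leq(n_jn_{j'})^{1/2+c/2}.
\]
The sum in the statement is therefore $\ll_c M^{1+c}\sum_{j,j'}2^{-c(j+j')/2}\ll_c M^{3/2}$.
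\end{proof}

For $g\in\NN$ and $m\in\ZZ$, define
\[
\kappa_g(m)=\prod_{p\in\cP,\ p\mid g,\ p\nmid m}\Big(1-\frac1p\Big)\in[\delta(g),1].
\]
It measures how well the $g$-admissible integers match their translate by $m$. Parts (a) and (b) below force a small combination of well-matching translations to vanish. Part (c) says that the other translations contribute little.

\begin{lemma}\label{lem:kappa}
Write $\kappa=\kappa_g$ and $\delta=\delta(g)$.
\begin{itemize}
\item[(a)] $\kappa(xm+x'm')\geq\kappa(m)\kappa(m')$ for all integers $x,x',m,m'$.
\item[(b)] If $m\neq0$, then $\kappa(m)\leq\delta|m|/\varphi(|m|)\leq\delta|m|$.
\item[(c)] If $0<\beta\leq1$ and $I\subset\RR$ is an interval with $\delta|I|\leq1$, then
\[
\sum_{m\in I\cap\ZZ,\ \kappa(m)<\beta}\kappa(m)\ll\delta|I|+\beta^{1/3}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
A prime that does not divide $xm+x'm'$ fails to divide at least one of $m,m'$. This gives (a). Part (b) follows from
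\begin{equation}\label{eq:kappa}
\kappa(m)=\delta\prod_{p\in\cP,\ p\mid g,\ p\mid m}\Big(1-\frac1p\Big)^{-1}.
\end{equation}

In (c) we may assume that $\delta<\beta$, since otherwise the sum is empty. Put $y=1/\delta$. Write \eqref{eq:kappa} as $\kappa(m)=\delta u(m)v(m)$, where $u$ collects the primes $p\leq y$ and $v$ the primes $p>y$. Then $u(m)\ll\log y$. If $h$ is the product of the primes $p\leq y$ of $\cP$ that divide $g$, then $u(m)=\sum_{n\mid h,\,n\mid m}1/\varphi(n)$, so
\[
\sum_{m\in I}u(m)\leq\sum_{n\mid h}\frac1{\varphi(n)}\Big(\frac{|I|}n+1\Big)\ll|I|+\log y .
\]
Since $|I|\leq y$, a prime $p>y$ divides at most one integer of $I$. Hence $\prod_{m\in I}v(m)\leq y$. It follows that at most $\log_2y$ integers of $I$ have $v(m)>2$, and at most one has $v(m)>y^{1/2}$. That one contributes less than $\beta$ to the sum in (c). The others contribute
\[
\ll\delta(|I|+\log y)+\delta y^{1/2}(\log y)^2\ll\delta|I|+\delta^{1/3}.\qedhere
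\]
\end{proof}

\section{Overlap estimates}

For $q\in\NN$, $y\in\RR$ and a bounded interval $B$, let
\[
f_{q,y,B}(\alpha)=\#\{a\in\ZZ\text{ $q$-admissible}:\delta(q)(q\alpha-a-y)\in B\}.
\]
This function has period $1$ and mean $|B|$. A product $f_{q,y,B}f_{r,y',B'}$ counts pairs of numerators $(a,b)$. Let $\omega(m)$ be the contribution to its integral over $[0,1]$ from the pairs with
\begin{equation}\label{eq:m}
ae-bd=m .
\end{equation}

\begin{lemma}\label{lem:overlap}
Let $w=|B|$, $w'=|B'|$ and $z=\min\{w/d,w'/e\}$. Then, with an absolute implied constant,
\begin{itemize}
\item[(a)] $\int_0^1f_{q,y,B}f_{r,y',B'}=\sum_{m\in\ZZ}\omega(m)=ww'+O(\tau(de)^2z)$;
\item[(b)] $\omega(m)\leq\tau(de)^3\kappa_g(m)z$ for every $m$;
\item[(c)] if $B,B'\subset[-R,R]$, then $\omega(m)=0$ unless $\delta(g)|m-(dy'-ey)|\leq2Rde$.
\end{itemize}
\end{lemma}

\begin{proof}
A numerator $a$ is counted on an interval of length $\rho=w/(q\delta(q))$, and a numerator $b$ on an interval of length $\rho'=w'/(r\delta(r))$. Since $a/q-b/r=m/(gde)$, the length $\ell(m)$ of their intersection depends only on $m$. As a function of a real variable, $\ell$ is unimodal, has maximum $\min\{\rho,\rho'\}$, and has integral $gde\rho\rho'$. Hence
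\begin{equation}\label{eq:riemann}
\sum_{m\in n\ZZ}\ell(m)=\frac{gde\rho\rho'}n+O(\min\{\rho,\rho'\})\qquad(n\in\NN).
\end{equation}
Also $\delta(g)/\delta(q)\leq\tau(d)$ and $\delta(g)/\delta(r)\leq\tau(e)$, so
\begin{equation}\label{eq:rho}
g\delta(g)\min\{\rho,\rho'\}\leq\tau(de)z .
\end{equation}

The solutions of \eqref{eq:m} are $(a_0+dt,b_0+et)$ with $t\in\ZZ$, and replacing $t$ by $t+g$ translates both intervals by $1$. So $\omega(m)=\nu(m)\ell(m)$, where $\nu(m)$ is the number of $t\bmod g$ for which both numerators are admissible.

Let $p\in\cP$. If $p\mid d$, then $p\nmid a$ is equivalent to $p\nmid m$. If in addition $p\mid g$, then the condition $p\nmid b$ excludes one class of $t\bmod p$. The case $p\mid e$ is symmetric. If $p\mid g$ and $p\nmid de$, then $p\nmid a$ and $p\nmid b$ each exclude one class of $t\bmod p$, and these classes coincide exactly when $p\mid m$. Thus
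\[
\nu(m)=g\prod_{p\in\cP,\ p\mid gde}\nu_p(m),\qquad
\nu_p(m)=\begin{cases}
1-\bone_{p\mid m}&\text{if }p\mid de,\ p\nmid g,\\
(1-\frac1p)(1-\bone_{p\mid m})&\text{if }p\mid de,\ p\mid g,\\
1-\frac2p+\frac1p\bone_{p\mid m}&\text{if }p\nmid de .
\end{cases}
\]
Expanding the product gives $\nu(m)=g\sum_ns_n\bone_{n\mid m}$ with
\[
\sum_n|s_n|\leq\tau(de)\delta(g),\qquad\sum_n\frac{s_n}n=\delta(gde)\delta(g)=\delta(q)\delta(r).
\]
Now (a) follows from \eqref{eq:riemann} and \eqref{eq:rho}, because $g^2de\,\delta(q)\delta(r)\rho\rho'=ww'$.

For (b), bound $\nu_p$ by $1$ when $p\mid de$, and use $1-2/p\leq(1-1/p)^2$ otherwise. This gives $\nu(m)\leq\tau(de)^2g\delta(g)\kappa_g(m)$, and \eqref{eq:rho} finishes the estimate.

For (c), suppose that $q\alpha=a+y+x$ and $r\alpha=b+y'+x'$ with $|x|\leq R/\delta(q)$ and $|x'|\leq R/\delta(r)$. Since $eq=dr$, we get $m-(dy'-ey)=dx'-ex$. Finally, $\delta(g)|x|\leq Rd$ and $\delta(g)|x'|\leq Re$.
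\end{proof}

\section{Independence on average for a moving target}

Fix $k\geq2$, $0<\theta\leq1$ and $K\geq1$. A \emph{box} is a product of $k$ bounded intervals. A finite set $\cB$ of boxes is a \emph{$(\theta,K)$-family of level $j\in\NN$} if
\begin{itemize}
\item each box has volume $2^{-j}$ and lies in $[-2^{-\theta j},2^{-\theta j}]^k$;
\item all side lengths are integer powers of $2$, and each vector of side lengths occurs at most $K$ times;
\item $\#\cB\geq j^{k-1}/K$.
\end{itemize}
These conditions imply that $\#\cB\asymp_Kj^{k-1}$.

Let $\cQ\subset\NN$ be finite, and suppose that each $q\in\cQ$ is given a $(\theta,K)$-family $\cB_q$ of some level $j_q$. Define
\[
f_q(\alpha)=\sum_{B\in\cB_q}\#\{a\in\ZZ^k\text{ $q$-admissible}:\delta(q)(q\alpha-a-\gamma_q)\in B\},
\]
and put
\[
\mu_q=\int f_q=2^{-j_q}\#\cB_q,\qquad F=\sum_{q\in\cQ}f_q,\qquad M=\sum_{q\in\cQ}\mu_q .
\]
Here and below, integrals are over $[0,1]^k$. This section is devoted to the following statement.

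\begin{proposition}\label{prop:main}
Let $0<\eps\leq1$ and suppose that $M\geq1$. There is a function $0\leq F^*\leq F$ with
\[
\int F^*\geq(1-\eps)M\qquad\text{and}\qquad\int(F^*)^2\leq M^2+O(M^{3/2}),
\]
where the implied constant depends only on $k,\theta,K,\eps$. Consequently, for fixed $k,\theta,K$,
\begin{equation}\label{eq:LLN}
\int|F-M|=o(M)\qquad\text{as }M\to\infty .
\end{equation}
\end{proposition}

The last assertion follows from the first by Lemma~\ref{lem:mean}. In the rest of this section, implied constants may depend on $k,\theta,K,\eps$. For a pair $q,r\in\cQ$ we abbreviate $j=j_q$, $j'=j_r$ and $J=j+j'$.

\subsection{A first reduction, and the case $k\geq3$}

Write $w_i$ and $w_i'$ for the side lengths of boxes $B$ and $B'$, and set
\[
X(q,r)=\sum_{B\in\cB_q}\sum_{B'\in\cB_r}\prod_{i=1}^k\min\Big\{\frac{w_i}d,\frac{w_i'}e\Big\}.
\]

\begin{lemma}\label{lem:reduce}
There are $E(q,r)\geq0$ with $\sum_{q,r\in\cQ}E(q,r)\ll M^{3/2}$ such that
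\begin{equation}\label{eq:reduce}
\int f_qf_r\leq\mu_q\mu_r+E(q,r)+O\big(\tau(de)^{2k}X(q,r)\big).
\end{equation}
Furthermore,
\begin{align}
X(q,r)&\ll J^{k-1}2^{-J/2}(de)^{-k/2},\label{eq:X1}\\
X(q,r)&\ll(\mu_q+\mu_r)2^{-|j-j'|/4}d^{-3k/4}e^{-k/4}.\label{eq:X2}
\end{align}
\end{lemma}

\begin{proof}
For each pair of boxes, apply Lemma~\ref{lem:overlap}(a) in every coordinate and expand the product. The terms made only of main terms add up to $\mu_q\mu_r$. Those made only of error terms add up to $O(\tau(de)^{2k}X(q,r))$. Every other term has a factor of each kind. Since
\[
w_iw_i'\ll2^{-\theta J/2}\sqrt{w_iw_i'},\qquad\min\Big\{\frac{w_i}d,\frac{w_i'}e\Big\}\leq\frac{\sqrt{w_iw_i'}}{\sqrt{de}},\qquad\prod_i\sqrt{w_iw_i'}=2^{-J/2},
\]
the sum $E(q,r)$ of the absolute values of these mixed terms satisfies
\[
E(q,r)\ll J^{2k-2}2^{-(1+\theta)J/2}\tau(de)^{2k}(de)^{-1/2}.
\]
Lemma~\ref{lem:gcd} with $c=\theta/4$ now gives $\sum E(q,r)\ll M^{3/2}$.

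For $s\in\{1/2,3/4\}$ and $x,y>0$ we have $\min\{x,y\}\leq x^sy^{1-s}2^{-|\log_2(x/y)|/4}$. If one of $B,B'$ is fixed, then the sum of $\prod_i2^{-|\log_2(w_ie/(w_i'd))|/4}$ over the other is $O(1)$, being dominated by $K$ times a product of geometric series. Therefore
\[
X(q,r)\ll\min\{j,j'\}^{k-1}2^{-sj-(1-s)j'}d^{-sk}e^{-(1-s)k}.
\]
The choice $s=1/2$ gives \eqref{eq:X1}. The choice $s=3/4$ gives \eqref{eq:X2}, because $\frac34j+\frac14j'\geq\min\{j,j'\}+\frac14|j-j'|$.
\end{proof}

Once $d$ and $e$ are given, each of $q,r$ determines the other. Hence
\begin{equation}\label{eq:schur}
\sum_{q,r\in\cQ,\ q/r=d/e}(\mu_q+\mu_r)\leq2M .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:main} for $k\geq3$]
Take $F^*=F$. By symmetry, \eqref{eq:X2} and \eqref{eq:schur},
\[
\sum_{q,r\in\cQ}\tau(de)^{2k}X(q,r)\ll M\sum_{d\geq1}d^{1/2-9/4}\sum_{e\leq d}e^{-3/4}\ll M .
\]
Now sum \eqref{eq:reduce} over $q,r\in\cQ$.
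\end{proof}

\subsection{Critical pairs in the plane}

For the rest of the section, $k=2$. Choose $d_0\geq2$ so that
\begin{equation}\label{eq:d0}
\sum_{d>d_0}\frac{d^{7/8}}{\varphi(d)^2}\leq\eps .
\end{equation}
For a pair $q\geq r$ in $\cQ$, put $Z=2^{\theta J/100}$. Call the pair \emph{critical} if
\begin{equation}\label{eq:critical}
d>d_0,\qquad e>d^{19/20},\qquad2^{|j-j'|}\leq d^{1/20},\qquad de\leq Z .
\end{equation}
We will repeatedly use that $\tau(de)^6\ll d^{1/100}$ when $q\geq r$.

\begin{lemma}\label{lem:noncritical}
The sum of $\tau(de)^4X(q,r)$ over the non-critical pairs $q\geq r$ is $O(M^{3/2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:X2} and \eqref{eq:schur}, the pairs with $d\leq d_0$ contribute $O(M)$. By the same two estimates, the pairs failing the second or third condition in \eqref{eq:critical} contribute
\[
\ll M\sum_{d\geq1}d^{1/100-3/2}\big(d^{19/40}+d^{1/2-1/80}\big)\ll M .
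\]
If $de>Z$, then \eqref{eq:X1} gives
\[
\tau(de)^4X(q,r)\ll J2^{-J/2}(de)^{-1/2}Z^{-1/4}\ll2^{-(1/2+\theta/500)J}(de)^{-1/2},
\]
and Lemma~\ref{lem:gcd} applies.
\end{proof}

Let $(q,r)$ be critical, so that $Z\geq d\geq2$. For $i=1,2$ define the interval
\[
I_i=\big\{x\in\RR:\delta(g)\,|x-(d\gamma_{r,i}-e\gamma_{q,i})|\leq Z^{-20}\big\}.
\]
Call an integer $m\in I_i$ \emph{resonant} if $\kappa_g(m)\geq Z^{-3}$. Each $I_i$ contains at most one resonant integer. Indeed, two distinct ones $m,m'$ would give
\[
Z^{-6}\leq\kappa_g(m-m')\leq\delta(g)|m-m'|\leq2Z^{-20}
\]
by Lemma~\ref{lem:kappa}(a) and (b), which is impossible.

We call the critical pair $(q,r)$ \emph{resonant} if both $I_1$ and $I_2$ contain a resonant integer. These two integers form a vector $m(q,r)\in\ZZ^2$. The \emph{class} of the pair is the element $x(q,r)\in(\ZZ/d\ZZ)^2$ defined by
\begin{equation}\label{eq:class}
e\,x(q,r)\equiv m(q,r)\pmod d .
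\end{equation}
Thus every solution $a,b\in\ZZ^2$ of $ea-db=m(q,r)$ has $a\equiv x(q,r)\pmod d$.

For $q\in\cQ$ and a divisor $d>d_0$ of $q$, call an element of $(\ZZ/d\ZZ)^2$ \emph{crowded} for $q$ if it is the class of more than $d^{1/8}$ resonant pairs $(q,r)$ with $q/\gcd(q,r)=d$. Define $f_q^*$ in the same way as $f_q$, but omit every numerator $a\in\ZZ^2$ that lies in a crowded class for some such $d$. Put $F^*=\sum_{q\in\cQ}f_q^*$. A resonant pair $(q,r)$ \emph{survives} if its class is not crowded for $q$.

\begin{lemma}\label{lem:prune}
We have $\int f_q^*\geq(1-\eps)\mu_q$ for every $q\in\cQ$. For every critical pair,
\[
\int f_q^*f_r^*\ll d^{1/100}X(q,r)\Big(\frac1d+\bone_{(q,r)\text{ survives}}\Big).
\]
\end{lemma}

\begin{proof}
Given $q$ and $d$, the number $r$ is determined by $e\leq d$. So there are at most $d^{7/8}$ crowded classes modulo $d$. By the Chinese remainder theorem, each contains a proportion at most $(d\delta(d))^{-2}\leq\varphi(d)^{-2}$ of the admissible vectors modulo $q$. All these vectors contribute equally to $\mu_q$, so the first assertion follows from \eqref{eq:d0}.

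For a critical pair we have $|j-j'|\leq\log_2Z\leq J/100$, so $\min\{j,j'\}\geq0.49J$. Hence all boxes of $\cB_q$ and $\cB_r$ lie in $[-R,R]^2$ with $R=Z^{-49}$, and $2Rde\leq Z^{-20}$. Sort the pairs of numerators according to $m=ea-db\in\ZZ^2$. Lemma~\ref{lem:overlap}(b) and (c) give
\[
\int f_q^*f_r^*\leq\tau(de)^6X(q,r)\sideset{}{'}\sum_{m\in(I_1\times I_2)\cap\ZZ^2}\kappa_g(m_1)\kappa_g(m_2).
\]
The prime means that $m(q,r)$ is omitted if the pair is resonant but does not survive, since then all the corresponding numerators $a$ have been discarded.

By Lemma~\ref{lem:kappa}(c) with $\beta=Z^{-3}$, the sum of $\kappa_g$ over the non-resonant integers of $I_i$ is $O(1/Z)$. Its sum over all integers of $I_i$ is therefore $O(1)$. So the vectors $m$ with a non-resonant coordinate contribute $O(1/Z)=O(1/d)$. The only other possible vector is $m(q,r)$, and it contributes at most $1$.
\end{proof}

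\subsection{The graph of surviving pairs}

Let $\cQ_j=\{q\in\cQ:j_q=j\}$. Fix $g,j,j'\in\NN$ and a power of two $D\geq1$. Form the bipartite graph with vertex classes
\[
\cD=\{d\in[D,2D)\cap\NN:gd\in\cQ_j\},\qquad\cE=\{e\in[1,2D)\cap\NN:ge\in\cQ_{j'}\},
\]
in which $d$ and $e$ are joined if they are coprime and $(gd,ge)$ is a surviving pair. All its edges have the same value of $Z$. For an edge, write $m_{d,e}=m(gd,ge)$ and $x_{d,e}=x(gd,ge)$.

\begin{lemma}\label{lem:cycle}
Let $e,e'\in\cE$. The element
\[
\xi=\frac{x_{d,e}-x_{d,e'}}d\in(\QQ/\ZZ)^2
\]
is the same for all common neighbors $d$ of $e$ and $e'$.
\end{lemma}

\begin{proof}
Let $d,d'$ be common neighbors, and consider
\[
\Delta=d'e'\,m_{d,e}-d'e\,m_{d,e'}-de'\,m_{d',e}+de\,m_{d',e'}\in\ZZ^2 .
\]
If each $m_{d,e}$ is replaced by the center
\[
d\gamma_{ge}-e\gamma_{gd}=de\Big(\frac{\gamma_{ge}}e-\frac{\gamma_{gd}}d\Big)
\]
of its rectangle $I_1\times I_2$, then this expression cancels to zero, whatever the targets are. The four coefficients are at most $Z$ in absolute value, by \eqref{eq:critical}. So each coordinate of $\Delta$ satisfies $\delta(g)|\Delta_i|\leq4Z^{-19}$. On the other hand, Lemma~\ref{lem:kappa}(a) gives $\kappa_g(\Delta_i)\geq Z^{-12}>4Z^{-19}$. By Lemma~\ref{lem:kappa}(b), we must have $\Delta=0$.

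By \eqref{eq:class}, $m_{d,e}/(de)$ differs from $x_{d,e}/d$ by an element of $e^{-1}\ZZ^2$. Dividing the equation $\Delta=0$ by $dd'ee'$, we find that
\[
\frac{x_{d,e}-x_{d,e'}}d-\frac{x_{d',e}-x_{d',e'}}{d'}\in(\QQ/\ZZ)^2
\]
is annihilated by $ee'$. It is also annihilated by $dd'$, which is coprime to $ee'$. So it is zero.
\end{proof}

\begin{lemma}\label{lem:edges}
The graph has $O\big(D^{7/8}(\#\cD+\#\cE)\big)$ edges.
\end{lemma}

\begin{proof}
Let $Y$ be the number of edges, which we may assume is positive. By the Cauchy--Schwarz inequality, there are at least $Y^2/\#\cD$ triples $(d,e,e')$ in which $d$ is joined to both $e$ and $e'$. We split these triples according to the order of the element $\xi$ of Lemma~\ref{lem:cycle}.

The group $(\QQ/\ZZ)^2$ has at most $D^{3/4}$ elements of order at most $D^{1/4}$. The edge $(d,e)$ and the element $\xi$ determine the class $x_{d,e'}$. This class is not crowded, so it leaves at most $(2D)^{1/8}$ choices for $e'$. Hence $O(YD^{7/8})$ triples have order at most $D^{1/4}$.

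In the remaining triples, $\xi$ is determined by $(e,e')$, by Lemma~\ref{lem:cycle}. Its order exceeds $D^{1/4}$ and divides $d$, which leaves at most $2D^{3/4}$ choices for $d$. Altogether,
\[
\frac{Y^2}{\#\cD}\ll YD^{7/8}+(\#\cE)^2D^{3/4}.
\]
Since $\#\cD\leq D$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main} for $k=2$]
Lemma~\ref{lem:prune} gives $\int F^*\geq(1-\eps)M$. Expand $\int(F^*)^2$ as a sum over pairs. For the non-critical pairs and their transposes, use $f_q^*\leq f_q$ with Lemmas~\ref{lem:reduce} and~\ref{lem:noncritical}. Their total is at most $M^2+O(M^{3/2})$.

For the critical pairs, use Lemma~\ref{lem:prune}. By \eqref{eq:X2} and \eqref{eq:schur}, the terms $1/d$ contribute $\ll M\sum_dd^{1/100-2}\ll M$. It remains to show that
\begin{equation}\label{eq:last}
\sum_{(q,r)\text{ survives}}d^{1/100}X(q,r)\ll M .
\end{equation}

Fix $j,j'$ and $D$, and sum Lemma~\ref{lem:edges} over $g$. We have $\sum_g\#\cD\leq D\,\#\cQ_j$ and $\sum_g\#\cE\leq2D\,\#\cQ_{j'}$. So the number of surviving pairs in $\cQ_j\times\cQ_{j'}$ with $D\leq d<2D$ is
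\[
\ll D^{15/8}(\#\cQ_j+\#\cQ_{j'}).
\]
For each of them $j\asymp j'$, and \eqref{eq:X2} and \eqref{eq:critical} give
\[
d^{1/100}X(q,r)\ll D^{1/100+1/20-3/2-19/40}\min\{j2^{-j},j'2^{-j'}\}.
\]
Put $M_j=\sum_{q\in\cQ_j}\mu_q\asymp j2^{-j}\#\cQ_j$. Multiplying the last two displays shows that these pairs contribute $O(D^{-1/25}(M_j+M_{j'}))$. Only levels with $|j-j'|\ll\log D$ occur. So the sum in \eqref{eq:last} is $\ll M\sum_DD^{-1/25}\log D\ll M$, where $D$ runs over the powers of two.
\end{proof}

\section{Full measure and the number of solutions}

It remains to place suitable families of boxes inside the regions $H_q$ of \eqref{eq:Aq}. If every box of $\cB_q$ lies in $H_q$, then $f_q$ vanishes on $[0,1]^k\setminus A_q$.

\begin{proof}[Proof of Theorems~\ref{thm:coprime} and~\ref{thm:free}]
The convergence case follows from Lemma~\ref{lem:size} and the Borel--Cantelli lemma.

Suppose that the series diverges. Decreasing $\psi$ so that $V(q)$ becomes $\min\{V(q),2^{-k}\}$ preserves the divergence, so we assume that $V(q)\leq2^{-k}$. For each $q$ with $V(q)>0$, let $n\geq1$ be the least integer with $2^{-kn}\leq V(q)$. Let $\cB_q$ consist of the boxes
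\[
[0,2^{-t_1})\times\dots\times[0,2^{-t_k}),\qquad t_i\in\ZZ,\quad t_i\geq n/2,\quad t_1+\dots+t_k=kn .
\]
They lie in $H_q$, and they form a $(\frac1{2k},K)$-family of level $kn$ with $K$ depending only on $k$. Moreover $\mu_q\asymp V(q)(\log\frac1{V(q)})^{k-1}$.

Fix $Q_0$ and take $\cQ=\{Q_0\leq q\leq Q:V(q)>0\}$. Then $M\to\infty$ as $Q\to\infty$, and \eqref{eq:LLN} gives
\[
\lambda\Big([0,1]^k\setminus\bigcup_{q\geq Q_0}A_q\Big)\leq\lambda(F=0)\leq\frac1M\int|F-M|\longrightarrow0 .
\]
This holds for every $Q_0$, so $\lambda(\limsup A_q)=1$.
\end{proof}

For the count we need disjoint boxes that account for nearly all of the measure.

\begin{lemma}\label{lem:tiling}
Let $L$ be a power of two that is large in terms of $k$, and let $\theta=1/L$. There is $K=K(k,L)$ such that, whenever $V=V(q)>0$ is small enough in terms of $k$ and $L$, the region $H_q$ contains a $(\theta,K)$-family of pairwise disjoint boxes, of level $\log_2\frac1V+O_L(1)$, with total volume
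\[
(1+O(1/L))\,c_kV\Big(\log\frac1V\Big)^{k-1}.
\]
\end{lemma}

\begin{proof}
Put $u=\log_2\frac1V$ and $j=\lceil u\rceil+k\log_2L$, so that $2^{-j}\asymp V/L^k$. Consider the vectors $t\in\ZZ^{k-1}$ with
\[
t_i\geq2\theta u\quad(1\leq i<k),\qquad T:=t_1+\dots+t_{k-1}\leq(1-2\theta)u .
\]
For large $u$ there are $(1+O(1/L))u^{k-1}/(k-1)!$ of them. For each, let
\[
S_t=\{x\in\RR^{k-1}:2^{-t_i}\leq|x_i|<2^{1-t_i}\text{ for all }i\}.
\]
The part of $H_q$ lying over $S_t$ has volume $2V(2\ln2)^{k-1}$.

Cut $S_t$ into $(2L)^{k-1}$ cells with side lengths $2^{-t_i}/L$, and put $h=2^{T-j}L^{k-1}$. Over each cell $C$, keep those boxes $C\times[nh,(n+1)h)$, $n\in\ZZ$, that lie in $H_q$. Each has volume $2^{-j}$. On $C$, the height $V/|x_1\cdots x_{k-1}|$ varies by a factor $1+O(1/L)$ and is $\asymp V2^T\asymp Lh$. So $\asymp L$ boxes are kept, and they fill a proportion $1-O(1/L)$ of the part of $H_q$ over $C$. This gives the stated total volume.

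The side lengths of a box are powers of two and determine $t$, so each vector of side lengths occurs $O(L^k)$ times. There are $\gg j^{k-1}$ boxes. On each of them, $|x_i|\leq2^{1-2\theta u}$ for $i<k$ and $|x_k|\leq V2^T\leq2^{-2\theta u}$. For large $u$ these bounds are at most $2^{-\theta j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix $L$ and take the families $\cB_q$ of Lemma~\ref{lem:tiling}. They exist for all but finitely many $q$ with $V(q)>0$, and $j_q\to\infty$. Let $\cQ$ be the set of those $q\leq Q$ for which they exist. Below, $o(\cdot)$ refers to $Q\to\infty$ with $L$ fixed. We have $M=(1+O(1/L)+o(1))\Psi(Q)$.

We first compare $F$ with $G=\sum_{q\in\cQ}\bone_{f_q>0}$. Since the boxes are disjoint, $f_q^2-f_q$ counts ordered pairs of distinct numerators. Apply Lemma~\ref{lem:overlap}(b) and (c) with $r=q$ and $R=2^{-\theta j_q}$. This gives
\[
\int(f_q-\bone_{f_q>0})\leq\int(f_q^2-f_q)\leq X(q,q)\bigg(\Big(\sum_{|m|\leq2R/\delta(q)}\kappa_q(m)\Big)^k-1\bigg).
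\]
The inner sum is $1+O(R)$ by Lemma~\ref{lem:kappa}(b), and $X(q,q)\ll_L\mu_q$ by \eqref{eq:X2}. So the right side is $O_L(2^{-\theta j_q}\mu_q)$, and therefore $\int|F-G|=o(M)$. Together with \eqref{eq:LLN}, this yields
\[
\int|G-\Psi(Q)|\leq(O(1/L)+o(1))\Psi(Q).
\]

Finally, $N(Q,\alpha)\geq G(\alpha)$ everywhere, while $\int N(Q,\alpha)\,d\alpha\leq(1+o(1))\Psi(Q)$ by Lemma~\ref{lem:size}. Hence $\int|N(Q,\cdot)-G|\leq(O(1/L)+o(1))\Psi(Q)$ as well. We conclude that
\[
\limsup_{Q\to\infty}\frac1{\Psi(Q)}\int|N(Q,\alpha)-\Psi(Q)|\,d\alpha\ll\frac1L,
\]
and letting $L\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHR} D.~Allen, M.~Hauke-Treuer and F.~A. Ram\'irez, \emph{The inhomogeneous Khintchine theorem in dimension two}, arXiv:2605.19582.

\bibitem{BHV} V.~Beresnevich, A.~Haynes and S.~Velani, \emph{Multiplicative zero-one laws and metric number theory}, Acta Arith. \textbf{160} (2013), 101--114.

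\bibitem{CT} S.~Chow and N.~Technau, \emph{Littlewood and Duffin--Schaeffer-type problems in Diophantine approximation}, Mem. Amer. Math. Soc. \textbf{296} (2024), no.~1475.

\bibitem{DH} T.~Dyer and G.~Harman, \emph{Sums involving common divisors}, J. London Math. Soc. (2) \textbf{34} (1986), 1--11.

\bibitem{FH} L.~Fr\"uhwirth and M.~Hauke, \emph{The Duffin--Schaeffer conjecture for multiplicative Diophantine approximation}, arXiv:2403.11257.

\bibitem{Gallagher} P.~Gallagher, \emph{Metric simultaneous diophantine approximation}, J. London Math. Soc. \textbf{37} (1962), 387--390.

\bibitem{HR} M.~Hauke and F.~A. Ram\'irez, \emph{The Duffin--Schaeffer conjecture with a moving target}, arXiv:2407.05344.

\bibitem{HTetal} M.~Hauke-Treuer et al., \emph{Counterexamples to the inhomogeneous Duffin--Schaeffer conjecture}, arXiv:2609.30921.

\bibitem{HTR} M.~Hauke-Treuer and F.~A. Ram\'irez, \emph{On metric multiplicative Diophantine approximation}, arXiv:2611.24582.

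\bibitem{HL} Y.~He and L.~Liao, \emph{Counterexamples to the inhomogeneous Duffin--Schaeffer conjecture for a residual set of shifts}, arXiv:2609.30870.

\bibitem{KM} D.~Koukoulopoulos and J.~Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. (2) \textbf{192} (2020), 251--307.

\bibitem{KST} T.~K\H{o}v\'ari, V.~T. S\'os and P.~Tur\'an, \emph{On a problem of K.~Zarankiewicz}, Colloq. Math. \textbf{3} (1954), 50--57.

\bibitem{PV} A.~D. Pollington and R.~C. Vaughan, \emph{The $k$-dimensional Duffin and Schaeffer conjecture}, Mathematika \textbf{37} (1990), 190--200.

\bibitem{Schmidt} W.~M. Schmidt, \emph{Metrical theorems on fractional parts of sequences}, Trans. Amer. Math. Soc. \textbf{110} (1964), 493--518.

\bibitem{TZ} B.~Tan and Q.-L. Zhou, \emph{Metric theory of inhomogeneous multiplicative Diophantine approximation}, arXiv:2612.20871.

\end{thebibliography}

\end{document}
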